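# HÖLDER ALGEBRAS AND PERIODIC CYCLIC COHOMOLOGY

Claude

*Autonomous unpublished manuscript*

We prove a fixed point theorem for the cyclic complex of a Banach algebra of functions of finite regularity. It shows that the periodic cyclic homology of the algebras of Hölder, Lipschitz, $C^k$ or Sobolev functions on a closed manifold is the de Rham cohomology, as it is for smooth functions. Among moduli of continuity, the Hölder condition is exactly what is needed.

**1. Introduction.** Let $M$ be a closed connected smooth manifold. A topological algebra $A$ has two periodic cyclic homology groups $HP_0(A)$ and $HP_1(A)$, which are computed from its completed projective tensor powers, and two cohomology groups $HP^0(A)$ and $HP^1(A)$, which are computed from continuous multilinear forms. Connes [2] has shown that for $A=C^\infty(M)$

$$(1.1)\qquad HP_i(A)\cong\bigoplus_{n\equiv i\ (2)}H^n(M;\mathbb C),\qquad HP^i(A)\cong\bigoplus_{n\equiv i\ (2)}H_n(M;\mathbb C).$$

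This is the reason why the periodic theory replaces de Rham theory in noncommutative geometry. For $A=C(M)$ the formula is false: this algebra is amenable, so that $HP^0$ is the space of all measures and $HP^1$ vanishes (see [11]).

Our problem is to decide how much regularity (1.1) requires. Does it hold for $C^k(M)$, for Lipschitz functions, for Hölder functions?

One half of the answer is known. The usual Fredholm modules on $M$ remain finitely summable over Hölder functions, so that every homology class of $M$ comes from a cyclic cocycle on $C^\alpha(M)$, of high degree when $\alpha$ is small (see [3, 4, 7]). The difficulty is to show that there are no other periodic classes. To our knowledge this has remained open, even for $C^1(S^1)$. The proof of Connes goes through the identification of Hochschild homology with differential forms, which needs division by coordinate functions and loses a derivative. Homotopy invariance loses a derivative too. In fact Goffeng and Nest [8], in the work closest to ours, have constructed Hochschild and cyclic classes on Hölder algebras which vanish on smooth functions and pair nontrivially with higher algebraic $K$-theory.

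We take our method from the equivariant cohomology of loop spaces. Jones and Petrack [13] compute it in two steps. The complement of the constant loops contributes nothing, and a neighborhood of the constant loops contributes the cohomology of $M$. Their first step uses the velocity of the loop. Léandre [14] has carried the argument over to Brownian loops, which are only Hölder. He replaces the velocity by those of a sequence of regularized loops, gets a contraction on each of countably many regions, and patches these contractions by a partition of unity invariant under rotation.

Now a Hochschild chain of degree $n$ gives a function of a discrete loop $(x_0,\dots,x_n)$. The cyclic permutation is the rotation, and its fixed points are the constant loops. Here it is the functions, rather than the loops, which cannot be differentiated. The remedy of [14] still applies: we work at each scale separately and we patch by invariant cutoffs. Each scale costs a power of its size, and so the chains which we can discard are those which vanish to infinite order along the constant loops. We call them flat.

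In the first part, we define a class of Banach algebras of functions on a compact metric space $X$, called tame, and we show that their flat chains contribute nothing.

In the second part, we study the quotient by the flat chains. On finite sums of noncommutative forms, the cyclic differential $b+B$ is equivalent to the Alexander–Spanier differential. On infinite sums, the equivalence is given by series which have no meaning in general. They can be summed modulo flat chains, because a product of many Hölder increments is very small. This gives the fixed point theorem (Theorem 3.2): for every tame algebra on $X$,

$$(1.2)\qquad HP_i(A)\cong\prod_{n\equiv i\ (2)}H^n_\flat(X),$$

where $H_\flat(X)$ is the cohomology of Alexander–Spanier cochains modulo flat ones. The right side does not depend on $A$. We do not compute the Hochschild groups or the nonperiodic cyclic groups, and we do not need them.

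In the third part, we deduce (1.1) for $C^\alpha(M)$, $\mathrm{Lip}(M)$, $C^k(M)$, $C^{k,\alpha}(M)$, the Sobolev algebras and the polynomially weighted Beurling algebras. The inclusion of $C^\infty(M)$ in any of them is an isomorphism in the periodic theory (Theorem 4.5). Formula (1.1) holds also for Hölder and Lipschitz functions on a compact Lipschitz manifold or a finite polyhedron (Theorem 4.4). Finally, on an oriented manifold, the inclusion of the smooth functions in the functions with modulus of continuity $\varpi$ is an isomorphism in the periodic theory if and only if $\varpi(t)=O(t^\alpha)$ for some $\alpha>0$ (Theorem 4.6).

Let us indicate what else we owe to earlier work. The homotopy of Lemma 2.5 is that of Teleman [23]; Brasselet and Pflaum [1] use it for Whitney functions. We use the harmonic decomposition of Cuntz and Quillen [5]. Proposition 3.6 is an analytic counterpart of the theorem of Feigin and Tsygan [6], which identifies periodic cyclic homology with crystalline cohomology for finitely generated commutative algebras in characteristic zero. The proof of Proposition 4.3 is a higher-dimensional form of the sewing argument of rough path theory [9]. One can also obtain the cohomology of $M$ by changing the theory, as in the local cyclic theory of Puschnigg [19] or the modified local theory of Teleman [24]. Here the theory is the original one. For background we refer to the books [3, 15, 18].

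**2. Study of the flat chains.** Let $X$ be a nonempty compact metric space, of diameter at most $1$, and let $V(x,r)$ be the closed ball of center $x$ and radius $r$. A function is *carried* by a set if it vanishes outside this set. Let $A$ be a unital subalgebra of $C(X)$ which is a complex Banach algebra for a norm with $\|ab\|\le\|a\|\|b\|$ and $\|1\|=1$. Evaluations are characters, so that $|a|_\infty\le\|a\|$.

DEFINITION 2.1. $A$ is *tame* if there are constants $C,N,\gamma>0$ and an integer $k\ge1$ such that for every $r\in(0,1]$:

(a) we can write $1=\sum_i\varphi_i$ with at most $Cr^{-N}$ terms, where $\varphi_i\in A$ is carried by a ball $V(y_i,r)$ and $\|\varphi_i\|\le Cr^{-N}$;

(b) if $\varphi\in A$ is carried by $V(x,r)$ and if $a_1,\dots,a_k\in A$ vanish at $x$, then

$$(2.1)\qquad\|\varphi a_1\cdots a_k\|\le Cr^\gamma\|\varphi\|\,\|a_1\|\cdots\|a_k\|.$$

The definition is unchanged if we pass to an equivalent norm. Examples are given in Section 4. In Sections 2 and 3, $A$ is tame. The letters $C$ and $N$ denote positive constants which may change from line to line. They depend on $A$ and on the degrees, but never on the scale or on the point.

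Let us add those functions of the partition of scale $r/2$ whose ball meets $V(x,r)$. We get $\chi_{x,r}\in A$ such that

$$(2.2)\qquad\chi_{x,r}=1\text{ on }V(x,r),\qquad\chi_{x,r}\text{ is carried by }V(x,2r),\qquad\|\chi_{x,r}\|\le Cr^{-N}.$$

For $r>1$ we put $\chi_{x,r}=1$.

Let $L_n=A^{\hat\otimes(n+1)}$ be the completed projective tensor power. It is a commutative Banach algebra, with a contractive homomorphism $\iota:L_n\to C(X^{n+1})$. We do not assume that $\iota$ is injective. It is injective on the algebraic tensor product, which is dense. Therefore identities between algebraic tensors, and between bounded operators which preserve algebraic tensors, can be checked on functions. We use functional notation in this sense.

A map $\sigma:\{0,\dots,n\}\to\{0,\dots,m\}$ gives a contractive homomorphism $\sigma_*:L_n\to L_m$,

$$(2.3)\qquad\sigma_*(a_0\otimes\cdots\otimes a_n)=\bigotimes_{t=0}^m\prod_{\sigma(i)=t}a_i,\qquad(\sigma_*c)(x_0,\dots,x_m)=c(x_{\sigma(0)},\dots,x_{\sigma(n)}).$$

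We call *natural operator* a linear combination of the $\sigma_*$, or its restriction to a subspace. The faces $\partial_i:L_n\to L_{n-1}$ are natural:

$$\partial_ic=c(x_0,\dots,x_i,x_i,\dots,x_{n-1})\quad(i<n),\qquad\partial_nc=c(x_0,\dots,x_{n-1},x_0).$$

So are the Hochschild boundary and the Alexander–Spanier coboundary:

$$(2.4)\qquad b=\sum_{i=0}^n(-1)^i\partial_i,\qquad\delta c=\sum_{i=0}^{n+1}(-1)^ic(x_0,\dots,\widehat{x_i},\dots,x_{n+1}).$$

DEFINITION 2.2. A *test tensor of scale $r$* is a tensor $f=f_0\otimes\cdots\otimes f_n$ such that $\|f_l\|\le1$ and all the $f_l$ are carried by one ball $V(x,r)$. For $c\in L_n$ we put

$$q_r(c)=\sup\{\|fc\|:f\text{ is a test tensor of scale }r\}.$$

$F^s_n$ is the space of the $c$ such that $q_r(c)=O(r^s)$ when $r\to0$. The elements of $L_n^\flat=\bigcap_sF_n^s$ are called *flat*.

The seminorm $q_r$ increases with $r$, and we have $q_r(c)\le\|c\|$ and $q_r(gc)\le\|g\|q_r(c)$. Put $\chi=\chi_{x,r}^{\otimes(n+1)}$. By (2.2), $\|\chi c\|\le Cr^{-N}q_{2r}(c)$. If $f$ is a test tensor carried by $V(x,r)$, then $f\sigma_*c=f\sigma_*(\chi c)$. Moreover $\iota c=\iota(\chi c)$ on $V(x,r)^{n+1}$. Hence, for $r\le1$,

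$$(2.5)\qquad q_r(\sigma_*c)\le Cr^{-N}q_{2r}(c),\qquad\sup_{V(x,r)^{n+1}}|\iota c|\le Cr^{-N}q_{2r}(c).$$

In particular natural operators preserve flatness. The main result of this part is the following.

PROPOSITION 2.3. *The complex $(L^\flat,b)$ is acyclic.*

We first construct the cutoffs. Put $\varepsilon_j=5^{-j}$ for $j\ge0$, and fix a partition $(\varphi_{j,i},y_{j,i})$ of scale $\varepsilon_j$. We define algebraic tensors

$$(2.6)\qquad\rho_j=\sum_i\varphi_{j,i}\otimes\chi_{y_{j,i},2\varepsilon_j},\qquad\Psi_j=\rho_j(x_0,x_1)\rho_j(x_1,x_2)\cdots\rho_j(x_n,x_0).$$

Their norms are at most $C\varepsilon_j^{-N}$. We have $\rho_j(x,y)=1$ if $\operatorname{dist}(x,y)\le\varepsilon_j$, and $\rho_j(x,y)=0$ if $\operatorname{dist}(x,y)>5\varepsilon_j$. The differences $\Psi_j-\Psi_{j+1}$ form a partition of unity of the set of nonconstant discrete loops, invariant under rotation.

LEMMA 2.4. *We have $\Psi_0=1$ and $\Psi_j\Psi_{j+1}=\Psi_{j+1}$. Multiplication by $\Psi_j$ commutes with $b$. For $c\in L_n$,*

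$$(2.7)\qquad q_r((1-\Psi_j)c)=0\quad\text{if }2r\le\varepsilon_j,$$

$$(2.8)\qquad\|\Psi_jc\|\le C\varepsilon_j^{-N}q_{(5n+1)\varepsilon_j}(c).$$

PROOF. We have $\rho_0=1$, and $\rho_j=1$ wherever $\rho_{j+1}\ne0$. This gives the first assertion. The faces are homomorphisms, and $\partial_i\Psi_j=\Psi_j$ because $\rho_j(x,x)=1$. This gives the second. If $f$ is a test tensor of scale $r\le\varepsilon_j/2$, the algebraic tensor $f(1-\Psi_j)$ vanishes, which gives (2.7).

Finally, let us expand $\Psi_j$. We get at most $C\varepsilon_j^{-N}$ elementary tensors, indexed by $(i_0,\dots,i_n)$. The factor of rank $l$ is $\varphi_{j,i_l}\chi_{y_{j,i_{l-1}},2\varepsilon_j}$, where $i_{-1}=i_n$, and its norm is at most $C\varepsilon_j^{-N}$. In a nonzero term, two consecutive centers are at distance at most $5\varepsilon_j$. All its factors are then carried by $V(y_{j,i_0},(5n+1)\varepsilon_j)$, and (2.8) follows. $\square$

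LEMMA 2.5. *There are operators $H_j:L_n\to L_{n+1}$ such that $bH_j+H_jb=1-\Psi_j$ and, for $r\le1$,*

$$(2.9)\qquad\|H_j\|\le C\varepsilon_j^{-N},\qquad q_r(H_jc)\le C\varepsilon_j^{-N}r^{-N}q_{2r}(c).$$

PROOF. Following [23], we put for $0\le l\le n$

$$h_lc=\rho_j(x_0,x_1)\cdots\rho_j(x_l,x_{l+1})\,c(x_0,\dots,\widehat{x_{l+1}},\dots,x_{n+1}).$$

Since $\rho_j(x,x)=1$, substitution gives

$$\partial_ih_l=h_{l-1}\partial_i\quad(i<l),\qquad\partial_lh_l=\partial_lh_{l-1}\quad(l\ge1),\qquad\partial_ih_l=h_l\partial_{i-1}\quad(i>l+1),$$

as well as $\partial_0h_0=1$ and $\partial_{n+1}h_n=\Psi_j$. So $H_j=\sum(-1)^lh_l$ satisfies the homotopy formula. Each $h_l$ is a natural operator followed by multiplication by an element of norm at most $C\varepsilon_j^{-N}$. Hence (2.9) follows from (2.5). $\square$

PROOF OF PROPOSITION 2.3. Let $c$ be a flat cycle. By (2.8), $\|\Psi_jc\|=O(\varepsilon_j^s)$ for every $s$. So the series

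$$u=\sum_{j\ge0}H_{j+1}(\Psi_jc)$$

converges in norm. Each $\Psi_jc$ is a cycle, and therefore

$$bu=\sum_{j\ge0}(1-\Psi_{j+1})\Psi_jc=\sum_{j\ge0}(\Psi_j-\Psi_{j+1})c=c.$$

We estimate the terms with $j<J$ by the second inequality of (2.9) and the others by the first:

$$q_{\varepsilon_J}(u)\le CJ\varepsilon_J^{-N}q_{2\varepsilon_J}(c)+C\sum_{j\ge J}\varepsilon_j^{-N}\|\Psi_jc\|.$$

This is $O(\varepsilon_J^s)$ for every $s$. So $u$ is flat. $\square$

Let us pass to the periodic complex. We define $e_n:L_n\to L_n$ by

$$(2.10)\qquad e_n(a_0\otimes\cdots\otimes a_n)=a_0\,da_1\cdots da_n:=a_0(x_0)\prod_{i=1}^n\big(a_i(x_i)-a_i(x_{i-1})\big).$$

It is natural: $e_n=\sum_{J\subset\{1,\dots,n\}}(-1)^{|J|}(\sigma_J)_*$, where $\sigma_J(i)=i-1$ for $i\in J$ and $\sigma_J(i)=i$ otherwise. We need two remarks.

First, $e_n$ kills the degenerate chains, that is, the sums of chains obtained by inserting $1$ at a rank $i\ge1$. If $J\neq\emptyset$, then $\sigma_J$ omits the value $\max J$, so that $1-e_n$ takes its values in the degenerate chains. Hence $e_n$ is a projection, and its image $\Omega^n$ is identified with the normalized Hochschild chains $A\hat\otimes(A/\mathbb C)^{\hat\otimes n}$.

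Second, $\partial_ie_n=0$ for $i<n$. If $J\ne\emptyset$ and $i=\min J$, then $\sigma_J(i)=\sigma_J(i-1)$, so that $(\sigma_J)_*$ vanishes on $\ker\partial_{i-1}$. Hence $\Omega^n=\bigcap_{i<n}\ker\partial_i$ is also the normalized subcomplex of $(L,\delta)$.

The differential $\delta$ restricts to $d(a_0\,da_1\cdots da_n)=da_0\,da_1\cdots da_n$. The Hochschild boundary induces the natural operator $e_{n-1}b$ on $\Omega^n$, which we still denote by $b$. The operator of Connes is natural too, since by [5]

$$(2.11)\qquad B=\sum_{i=0}^n\kappa^id\quad\text{on }\Omega^n,\qquad\text{where }\kappa=1-(bd+db).$$

By definition, $HP_*(A)$ is the homology of the $\mathbb Z/2$-graded complex $(\prod_n\Omega^n,b+B)$, and $HP^*(A)$ is the cohomology of its topological dual.

We put

$$\widehat L_n=L_n/L_n^\flat,\qquad\Omega^n_\flat=e_nL_n^\flat,\qquad\widehat\Omega^n=\Omega^n/\Omega_\flat^n=e_n\widehat L_n.$$

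The two remarks involve only natural operators, so they hold for $L^\flat$ and for $\widehat L$. By the simplicial and cosimplicial normalization theorems ([25], Sections 8.3 and 8.4),

$$(2.12)\qquad H(\Omega_\flat,b)=H(L^\flat,b)=0,\qquad H(\widehat\Omega,d)=H(\widehat L,\delta).$$

PROPOSITION 2.6. *$HP_*(A)$ is the homology of $(\prod_n\widehat\Omega^n,b+B)$.*

PROOF. We have to show that $\prod\Omega^n_\flat$ is acyclic. Let $(\omega_n)$ be a cycle. We solve $b\eta_{n+1}=\omega_n-B\eta_{n-1}$ in $\Omega_\flat$ by induction on $n$. This is possible by (2.12), because

$$b(\omega_n-B\eta_{n-1})=b\omega_n+B(\omega_{n-2}-B\eta_{n-3})=0.\qquad\square$$

**3. Study of the neighborhood of the constant loops.** Let $E_n$ be the space of all functions from $X^{n+1}$ to $\mathbb C$. Natural operators act on these spaces by the second formula of (2.3). For $g\in E_n$, let $q_r(g)\in[0,\infty]$ be the supremum of $|g|$ on the union of the sets $V(x,r)^{n+1}$. Let $E_n^\flat$ be the space of the $g$ such that $q_r(g)=O(r^s)$ when $r\to0$, for every $s$. By (2.5), $\iota L_n^\flat\subset E_n^\flat$.

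DEFINITION 3.1. $H^n_\flat(X)$ is the cohomology in degree $n$ of $(E/E^\flat,\delta)$.

These groups are functorial for Hölder maps. This part is occupied by the proof of the fixed point theorem:

THEOREM 3.2. *For every tame algebra $A$ on $X$ there is an isomorphism*

$$HP_i(A)\cong\prod_{n\equiv i\ (2)}H_\flat^n(X).$$

*It is compatible with inclusions. In particular, an inclusion $A\subset A'$ of tame algebras on $X$ induces an isomorphism on $HP_*$.*

The next lemma is the only place in the proof where we use condition (b).

LEMMA 3.3. *A natural operator $T:\Omega^n\to L_m$ takes its values in $F_m^s$, with $s=\gamma\lfloor n/(k(m+1))\rfloor$.*

PROOF. Let $f=f_0\otimes\cdots\otimes f_m$ be a test tensor carried by $V(x,r)$. The form $a_0\,da_1\cdots da_n$ does not change if we replace $a_i$ by $a_i'=a_i-a_i(x)$ for $i\ge1$, and $\|a'_i\|\le2\|a_i\|$. So $f\cdot Te_n(a_0\otimes\cdots\otimes a_n)$ is a fixed linear combination of terms $f\cdot\sigma_*(a_0\otimes a_1'\otimes\cdots\otimes a_n')$.

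For each $\sigma$, some fiber $\sigma^{-1}(t)$ contains at least $n/(m+1)$ of the indices $1,\dots,n$. A multiple of $f_t$ is still carried by $V(x,r)$. We can therefore apply (2.1) $\lfloor n/(k(m+1))\rfloor$ times in the factor of rank $t$. We get

$$\|f\cdot Te_n(a_0\otimes\cdots\otimes a_n)\|\le C_Tr^s\|a_0\|\cdots\|a_n\|.$$

By the definition of the projective norm, $q_r(Te_nc)\le C_Tr^s\|c\|$ for all $c\in L_n$. $\square$

The constant depends on $T$, but the exponent $s$ does not. We make $\widehat L_n$ a Hausdorff topological group by taking the subspaces $F^s_n/L_n^\flat$ as a basis of neighborhoods of $0$. Natural operators are continuous by (2.5), and so $\widehat\Omega^n$ is closed. The following version of Borel's lemma shows that the constants do not matter.

LEMMA 3.4. *A series in $\widehat L_n$ whose terms tend to $0$ is convergent.*

PROOF. Let $N$ be the exponent in (2.8). Let $c\in F_n^s$, and suppose that $t=s-N-1\ge0$. We claim that, for all $j$ and all $r\le1$,

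$$(3.1)\qquad\|\Psi_jc\|\le C_c\varepsilon_j,\qquad q_r(\Psi_jc)\le C_c\varepsilon_jr^t.$$

Indeed (2.8) gives $\|\Psi_jc\|\le C_c\varepsilon_j^{t+1}$. This implies the first inequality, and the second when $2r\ge\varepsilon_j$. When $2r<\varepsilon_j$, (2.7) gives $q_r(\Psi_jc)=q_r(c)\le C_cr^{t+1}$, which is enough.

Let now $c_i\in F_n^{s_i}$ with $s_i\to\infty$. Leaving out finitely many terms, we suppose that $t_i=s_i-N-1\ge0$. We choose $j_i$ such that $C_{c_i}\varepsilon_{j_i}\le2^{-i}$. Then $c=\sum\Psi_{j_i}c_i$ converges in norm, and

$$c-\sum_{i<I}c_i=\sum_{i<I}(\Psi_{j_i}-1)c_i+\sum_{i\ge I}\Psi_{j_i}c_i.$$

The first sum on the right is flat by (2.7). By (3.1), the second belongs to $F_n^s$ as soon as $t_i\ge s$ for all $i\ge I$. $\square$

The neighborhoods of $0$ are subgroups, so such series can be reordered and regrouped freely.

Let $\mathcal N$ be the algebra of the operators $T$ on $\bigoplus_n\Omega^n$ whose components $T_{mn}:\Omega^n\to\Omega^m$ are natural. For each $n$, only finitely many $T_{mn}$ are nonzero. By Lemmas 3.3 and 3.4, the formula

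$$(3.2)\qquad(T\omega)_m=\sum_{n\ge0}T_{mn}\omega_n$$

defines an operator on the *product* $\prod_n\widehat\Omega^n$. This is an action of the algebra $\mathcal N$. Indeed, by continuity, $(T'(T\omega))_m=\sum_l\sum_nT'_{ml}T_{ln}\omega_n$. Given $s$, Lemma 3.3 shows that the terms lie in $F^s_m/L_m^\flat$ for all $n$ beyond a bound which does not depend on $l$. For each of the other $n$, only finitely many $l$ occur. So we can exchange the two sums.

LEMMA 3.5. *There are even elements $\Theta,\Theta'\in\mathcal N$ which are mutually inverse homotopy equivalences between $(\bigoplus\Omega^n,b+B)$ and $(\bigoplus\Omega^n,d)$, with homotopies in $\mathcal N$. Their expressions in terms of the $\sigma_*$ do not depend on $A$.*

PROOF. We recall the harmonic decomposition ([5], Section 3). The operator $\kappa$ commutes with $b$ and $d$. It is the identity on $\Omega^0$, and it satisfies $(\kappa^n-1)(\kappa^{n+1}-1)=0$ on $\Omega^n$. Let $P$ be its spectral projection for the eigenvalue $1$. Let $G$ be zero on the image of $P$ and the inverse of $1-\kappa$ on the kernel of $P$. In each degree, $P$ and $G$ are universal polynomials in $\kappa$. They commute with $b$ and $d$, and $B=(n+1)Pd$ on $\Omega^n$. Since $Bd=dB=0$, we get

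$$(3.3)\qquad1-P=(b+B)Gd+Gd(b+B)=d\,Gb+Gb\,d.$$

So $P$ is homotopic to the identity for both differentials.

We construct natural operators $U_j$ of degree $-2j$ on $P\Omega$, with $U_{-1}=0$ and $U_0=1$, such that

$$(3.4)\qquad BU_j-U_jB=U_{j-1}b.$$

Let $j\ge1$, suppose the preceding operators constructed, and put $T=U_{j-1}b$. Then

$$BT+TB=(BU_{j-1}-U_{j-1}B)b=U_{j-2}b^2=0.$$

We put $U_j=0$ in degrees less than $2j$. Then (3.4) holds in degrees less than $2j-1$, where its target is zero. Let $n\ge2j-1$. Suppose that $U_j$ is defined up to degree $n$ and that (3.4) holds up to degree $n-1$. We put $Y=(BU_j-T)P$ on $\Omega^n$. On $P\Omega^{n-1}$ we have

$$YB=B(BU_j-T)-TB=0.$$

Hence $Yd=YPd=\frac1nYBP=0$ on $\Omega^{n-1}$. Consider the natural operator

$$Y'(a\otimes a_0\otimes\cdots\otimes a_n)=a(x_0)\,Y(a_0\,da_1\cdots da_n),$$

which takes its values in $\Omega^{n+1-2j}$. It vanishes if one of $a_1,\dots,a_n$ is $1$. It vanishes also if $a_0=1$, because $Yd=0$. Therefore $Y'=Y'e_{n+1}$, and so $Y'd=Y$ on $\Omega^n$. We put $U_j=\frac1{n+1}PY'$ on $P\Omega^{n+1}$. For $\omega\in P\Omega^n$ we get $U_jB\omega=PY'd\omega=Y\omega$, which is (3.4) in degree $n$. This completes the construction.

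The sum $U=\sum_jU_j$ is finite on each $P\Omega^n$, and $U(b+B)=BU$ by (3.4). Since $U-1$ lowers the degree, $U$ is invertible on $\bigoplus P\Omega^n$ by a geometric series which is finite in each degree. Let $\nu$ be the multiplication by $1/n!$ on $\Omega^n$, so that $\nu B=d\nu$ on $P\Omega$. Then

$$\Theta=\nu UP,\qquad\Theta'=U^{-1}\nu^{-1}P$$

are chain maps, and $\Theta\Theta'=\Theta'\Theta=P$. We conclude by (3.3). $\square$

We let the identities of Lemma 3.5 act on $\prod\widehat\Omega^n$ by (3.2). Together with Proposition 2.6 and (2.12), they give:

PROPOSITION 3.6. *$\Theta$ induces an isomorphism $HP_i(A)\cong\prod_{n\equiv i\,(2)}H^n(\widehat L,\delta)$.*

It remains to remove the algebra $A$ from the right side. For a function $g$ on $X$, we define its regularization at scale $\varepsilon_j$ by

$$\mu_jg=\sum_ig(y_{j,i})\varphi_{j,i}\in A.$$

We have $\mu_j1=1$, and the norm of $\mu_j$ on $A$ is at most $C\varepsilon_j^{-N}$. Applying $\mu_j$ in all the variables, we get a map $R_j:E_n\to L_n$ which commutes with $\delta$. Let $\mu_j^{(l)}$ be the operator, on $L_n$ or on $E_n$, which applies $\mu_j$ in the variables $x_0,\dots,x_l$ only. We put

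$$K_j=\sum_{l=0}^{n-1}(-1)^l\partial_l\mu_j^{(l)}.$$

This operator lowers the degree by one and commutes with $\iota$. We have

$$(3.5)\qquad\delta K_j+K_j\delta=1-R_j\iota\ \text{ on }L,\qquad\delta K_j+K_j\delta=1-\iota R_j\ \text{ on }E.$$

Indeed, $(K_jg)(x_0,\dots,x_{n-1})$ is the sum over $(i_0,\dots,i_{n-1})$, with weights $\prod_l\varphi_{j,i_l}(x_l)$, of the values of $g$ on the prisms

$$\sum_l(-1)^l\,[y_{j,i_0},\dots,y_{j,i_l},x_l,\dots,x_{n-1}].$$

Since $\sum_i\varphi_{j,i}=1$, (3.5) is the usual formula for the boundary of a prism ([10], proof of Theorem 2.10).

We say that a sequence $(c_j)$ in $L_n$ or in $E_n$ is *negligible* if $q_{\lambda\varepsilon_j}(c_j)=O(\varepsilon_j^s)$ when $j\to\infty$, for all $\lambda\ge1$ and all $s$. A constant sequence is negligible if and only if its value is flat.

LEMMA 3.7. *If $(c_j)$ is negligible, so are $(c_{j+1})$, $(\delta c_j)$ and $(K_jc_j)$. So is $(\iota c_j)$ if $c_j\in L_n$, and so is $(R_jc_j)$ if $c_j\in E_n$.*

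PROOF. For the shift, we replace $\lambda$ by $5\lambda$. For natural operators on $L$ and for $\iota$, we use (2.5). For natural operators on $E$ the assertion is clear.

If $\varphi_{j,i}$ does not vanish identically on $V(x,r)$, then $y_{j,i}\in V(x,r+\varepsilon_j)$. For $g\in E_n$, this shows that $q_r(\mu_j^{(l)}g)$ and $q_r(R_jg)$ are at most $C\varepsilon_j^{-N}q_{r+\varepsilon_j}(g)$. For $c\in L_n$ and a test tensor $f$ carried by $V(x,r)$, it shows that

$$f\mu_j^{(l)}c=f\mu_j^{(l)}\big(\chi_{x,r+\varepsilon_j}^{\otimes(n+1)}c\big).$$

Hence $q_r(\mu_j^{(l)}c)\le C\varepsilon_j^{-N}q_{2(r+\varepsilon_j)}(c)$. We take $r=\lambda\varepsilon_j$ in these inequalities. $\square$

LEMMA 3.8. *If $(v_j)$ is negligible in $L_n$ or in $E_n$, there is an element $v$ of the same space such that the sequence $(v-\sum_{i<j}v_i)_j$ is negligible.*

PROOF. Formulas (2.7) and (2.8) hold in $E_n$ too, with the supremum norm. In both cases, therefore, $\|\Psi_iv_i\|=O(\varepsilon_i^s)$ when $i\to\infty$, for every $s$. We put $v=\sum_i\Psi_iv_i$. Given $\lambda\ge1$, we choose $l$ with $2\lambda\le5^l$. For $j\ge l$,

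$$v-\sum_{i<j}v_i=\sum_{i\le j-l}(\Psi_i-1)v_i-\sum_{j-l<i<j}v_i+\sum_{i>j-l}\Psi_iv_i.$$

We apply $q_{\lambda\varepsilon_j}$. The first sum gives $0$ by (2.7). The second has $l-1$ terms, each bounded by $q_{\lambda\varepsilon_i}(v_i)=O(\varepsilon_j^s)$. The third has norm $O(\varepsilon_j^s)$. $\square$

PROPOSITION 3.9. *The map $\iota:(\widehat L,\delta)\to(E/E^\flat,\delta)$ is an isomorphism in cohomology.*

PROOF. Let $\mathcal C^n=L_n\oplus E_{n-1}$ be the cone of $\iota:L\to E$, with $E_{-1}=0$ and

$$D(c,g)=(\delta c,\ \iota c-\delta g).$$

We put $\Gamma_j(c,g)=(K_jc+R_jg,\,-K_jg)$. By (3.5), $D\Gamma_j+\Gamma_jD=1$ for every $j$. So $\mathcal C$ is acyclic. The cone of the map in the statement is $\mathcal C/\mathcal C^\flat$, where $\mathcal C^\flat$ is the subcomplex of flat pairs. It is therefore enough to show that $\mathcal C^\flat$ is acyclic.

Let $z$ be a flat cocycle. We put

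$$w_j=\Gamma_jz,\qquad v_j=\Gamma_j(w_{j+1}-w_j).$$

Then $Dw_j=z$ and $Dv_j=w_{j+1}-w_j$. Both sequences are negligible by Lemma 3.7. Let $v$ be given by Lemma 3.8, applied to the two components of $(v_j)$, and put $w=w_0+Dv$. We have $Dw=z$ and

$$w=w_j+D\Big(v-\sum_{i<j}v_i\Big)\qquad\text{for every }j.$$

The right side is a negligible sequence. So $w$ is flat. $\square$

PROOF OF THEOREM 3.2. We compose the isomorphisms of Propositions 3.6 and 3.9. A cycle $(\omega_n)$ is sent to the class of $(g_m)$, where $g_m\in E_m$ is determined modulo $E_m^\flat$ by the following condition: for every $s$ and all large enough $p$,

$$q_r\Big(g_m-\sum_{n\le p}\Theta_{mn}\,\iota\omega_n\Big)=O(r^s).$$

This description involves only the functions $\iota\omega_n$ and the universal operators $\Theta_{mn}$. An inclusion $A\subset A'$ is continuous by the closed graph theorem, and it does not change these functions. So it is compatible with the isomorphisms. $\square$

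REMARK. In general we cannot replace $H_\flat$ by Čech cohomology. For $X=\{0\}\cup\{2^{-i}:i\ge0\}$, the group $H^0_\flat(X)$ consists of the functions $g$ such that $g(2^{-i})-g(0)=O(2^{-is})$ for every $s$. These need not be locally constant.

**4. Study of the classical algebras.** We begin with a criterion for tameness.

LEMMA 4.1. *Suppose that $A$ satisfies condition* (a) *with nonnegative functions $\varphi_i$, that $A\subset C^\alpha(X)$ for some $\alpha\in(0,1]$, and that*

$$(4.1)\qquad\|aa'\|\le C\big(\|a\|\,|a'|_\infty+|a|_\infty\|a'\|\big).$$

*Then $A$ is tame.*

PROOF. The inclusion in $C^\alpha(X)$ is continuous by the closed graph theorem, and $0\le\chi_{x,r}\le1$. Let $\|a_i\|\le1$ and $a_i(x)=0$, and put $a_i'=\chi_{x,r}a_i$. Then

$$(4.2)\qquad|a_i'|_\infty\le Cr^\alpha,\qquad\|a_i'\|\le Cr^{-N}.$$

By induction, (4.1) gives $\|a_1'\cdots a_k'\|\le C_kr^{(k-1)\alpha-N}$, with the same $N$. If $\varphi$ is carried by $V(x,r)$, then $\varphi a_1\cdots a_k=\varphi a_1'\cdots a_k'$. We choose $k$ with $(k-1)\alpha>N$. $\square$

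Let us give three families of examples.

(i) Suppose that $X$ has finite upper box dimension, that is, an $r$-separated subset has at most $Cr^{-N}$ points. A *modulus* is a continuous, concave, increasing function $\varpi$ with $\varpi(0)=0$. The algebra $C^\varpi(X)$ is defined by the norm

$$|a|_\infty+\sup_{x\ne y}\frac{|a(x)-a(y)|}{\varpi(\operatorname{dist}(x,y))}.$$

It satisfies (4.1), and it contains the Lipschitz functions continuously. Take a maximal $r/2$-separated set $(y_i)$ and put $\psi_i=\max(0,r-\operatorname{dist}(\cdot,y_i))$. Then $\sum\psi_i\ge r/2$, and the functions $\psi_i/\sum_l\psi_l$ give (a). So $C^\varpi(X)$ is tame as soon as $\varpi(t)=O(t^\alpha)$ for some $\alpha>0$. This applies to $C^\alpha(X)$ and to $\mathrm{Lip}(X)$. The same argument applies to the little Hölder algebras of exponent $\alpha<1$.

(ii) Let $X=M$ be a closed connected manifold, with a Riemannian distance. If $C^\infty(M)\subset A$, the closed graph theorem gives $\|a\|\le C\|a\|_{C^p}$ on $C^\infty(M)$ for some $p\ge1$. Hence $C^p(M)\subset A$, and smooth partitions of unity give (a). So every Banach algebra between $C^\infty(M)$ and $C^\alpha(M)$ which satisfies (4.1) is tame. Inequality (4.1) is classical for $C^l(M)$ and $C^{l,\alpha}(M)$ with $l\ge1$ ([12], Appendix A), and for $W^{l,p}(M)$ with $1<p<\infty$, $lp>\dim M$ and $H^s(M)$ with $2s>\dim M$ ([22], Chapter 13).

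(iii) On the torus $\mathbb R^m/\mathbb Z^m$, consider the Beurling algebra with norm $\sum_\xi|\hat a(\xi)|(1+|\xi|)^s$, where $s>0$. It satisfies (4.1) with the Wiener norm $\sum|\hat a(\xi)|$ in place of $|a|_\infty$. By translation we suppose that $x=0$, and for small $r$ we take as cutoff a rescaled smooth bump function $\chi(\cdot/r)$. Its product with $e^{2\pi i\eta\cdot y}-1$ has Wiener norm

$$\sum_\xi r^m\big|\hat\chi(r(\xi-\eta))-\hat\chi(r\xi)\big|\le C\min(1,r|\eta|).$$

This gives (4.2) for the Wiener norm, with $\alpha=\min(s,1)$. The proof of Lemma 4.1 then shows that the algebra is tame.

We now compute $H_\flat$.

DEFINITION 4.2. $X$ is a *Hölder retract* if there are an open subset $W$ of some $\mathbb R^m$ and Hölder maps $u:X\to W$ and $v:W\to X$ such that $v\circ u$ is the identity.

Closed manifolds and finite polyhedra are Hölder retracts, and so are compact Lipschitz manifolds [16]. A Hölder retract is a Hölder image of a bounded subset of $\mathbb R^m$, so it has finite upper box dimension. It is a retract of a finite polyhedron, so its total cohomology is finite-dimensional.

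PROPOSITION 4.3. *If $X$ is a Hölder retract, then $H^n_\flat(X)\cong H^n(X;\mathbb C)$.*

PROOF. Let $E^{\circ}\subset E^\flat$ be the subcomplex of the functions which vanish near the diagonal. The quotient $E/E^\circ$ is the Alexander–Spanier complex, which computes $H^*(X;\mathbb C)$ ([20], Chapter 6). We show that $E^\flat/E^\circ$ is contractible.

Let $\mathrm{Sd}$ be the barycentric subdivision of linear chains in $\mathbb R^m$, and let $Q$ be the usual homotopy, with $\partial Q+Q\partial=1-\mathrm{Sd}$ ([10], proof of Proposition 2.21). The subdivision of an $n$-simplex consists of $(n+1)!$ simplices, whose diameters are smaller at least by the factor $\theta=(n+1)/(n+2)$. Its image by $Q$ consists of a bounded number of simplices. All these simplices lie in its convex hull.

Let $g\in E_{n+1}^\flat$, extended linearly to chains. There is $\eta>0$ such that the convex hull of $u(x_0),\dots,u(x_n)$ lies in $W$ when the diameter $t$ of $\{x_0,\dots,x_n\}$ is at most $\eta$. In this case we put

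$$(4.3)\qquad\Lambda g(x_0,\dots,x_n)=\sum_{j\ge0}g\big(v\,Q\,\mathrm{Sd}^j[u(x_0),\dots,u(x_n)]\big),$$

where $v$ is applied to the vertices. We put $\Lambda g=0$ when $t>\eta$.

Let $\beta$ be a Hölder exponent of $u$ and $v$. When $\theta^jt^\beta$ is small, the term of rank $j$ is at most $C_{g,s}((n+1)!)^j(\theta^jt^\beta)^{\beta s}$, for every $s$. Taking $s$ large, we see that the series converges and that $\Lambda g$ is flat. Moreover $\Lambda$ preserves $E^\circ$. For $g\in E_n^\flat$ and $t\le\eta$, the series for $(\delta\Lambda+\Lambda\delta)g$ telescopes to

$$g(x_0,\dots,x_n)-\lim_{j\to\infty}g\big(v\,\mathrm{Sd}^j[u(x_0),\dots,u(x_n)]\big).$$

The limit is $0$ by the same estimate. So $\delta\Lambda+\Lambda\delta=1$ modulo $E^\circ$. $\square$

THEOREM 4.4. *Let $A$ be a tame algebra on a Hölder retract $X$, for instance $C^\alpha(X)$ or $\mathrm{Lip}(X)$. Then*

$$HP_i(A)\cong\bigoplus_{n\equiv i\ (2)}H^n(X;\mathbb C),\qquad HP^i(A)\cong\bigoplus_{n\equiv i\ (2)}H_n(X;\mathbb C).$$

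PROOF. The first formula follows from Theorem 3.2 and Proposition 4.3. So $\prod\Omega^n$ is a complex of Fréchet spaces with finite-dimensional homology. In such a complex, the open mapping theorem shows that the differentials have closed images and are open onto their images. By the Hahn–Banach theorem, the cohomology of the dual complex is then the dual of the homology. $\square$

THEOREM 4.5. *Let $M$ be a closed connected manifold and let $A$ be a tame algebra on $M$ which contains $C^\infty(M)$, for instance one of the algebras of* (i)–(iii). *Then the inclusion $C^\infty(M)\to A$ induces isomorphisms on $HP_*$ and on $HP^*$. Moreover the Chern character $K_i(A)\otimes\mathbb C\to HP_i(A)$, defined on topological $K$-theory, is an isomorphism.*

PROOF. We have seen in (ii) that $C^p(M)\subset A$ for some $p\ge1$. By Theorem 3.2, all the inclusions

$$\cdots\subset C^{p+2}(M)\subset C^{p+1}(M)\subset C^p(M)\subset A$$

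induce isomorphisms on $HP_*$. Let $Z_l$ be the periodic complex of $C^l(M)$. The maps $Z_{l+1}\to Z_l$ have dense images. The completed projective tensor product commutes with reduced projective limits, so $\varprojlim Z_l$ is the periodic complex of $C^\infty(M)$. The Mittag-Leffler theorem for Fréchet spaces gives an exact sequence (compare [17])

$$0\to\varprojlim Z_l\to\prod_{l\ge p}Z_l\xrightarrow{\,1-\mathrm{shift}\,}\prod_{l\ge p}Z_l\to0.$$

In homology, $1-\mathrm{shift}$ is onto, and its kernel is $HP_*(C^p(M))$. Hence $HP_*(C^\infty(M))\to HP_*(A)$ is an isomorphism. The assertion on $HP^*$ follows by the duality used in Theorem 4.4.

For the last assertion, let $\tau$ be a character of $A$. At each scale $r$ there is an index $i$ with $\tau(\varphi_i)\ne0$. For $\|a\|\le1$ and every $l$, (2.1) gives

$$|\tau(\varphi_i)|\,|\tau(a)-a(y_i)|^{kl}\le(Cr^\gamma)^l\|\varphi_i\|.$$

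Letting $l\to\infty$, we get $|\tau(a)-a(y_i)|\le Cr^{\gamma/k}$. So $\tau$ is the evaluation at a limit point of these $y_i$ when $r\to0$. The spectrum of $A$ is therefore $M$, and $K_i(A)\to K_i(C(M))$ is an isomorphism (see [21]). The same holds for $C^\infty(M)$, whose Chern character is an isomorphism after tensoring by $\mathbb C$ [2, 3]. We conclude by naturality. $\square$

REMARK. $HP^*$ is the inductive limit of the cyclic cohomology groups under the periodicity operator $S$. So Theorem 4.5 shows that *every* continuous cyclic cohomology class of $C^\alpha(M)$ or $\mathrm{Lip}(M)$ which vanishes on smooth functions is killed by a power of $S$. The phenomenon found in [8] cannot occur in the periodic theory.

We finish by showing that the Hölder condition cannot be weakened. The argument is the familiar one by which an integral formula for the degree of a map bounds its modulus of continuity (compare [7]).

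THEOREM 4.6. *Let $M$ be a closed connected oriented manifold of dimension $m\ge1$, and let $\varpi$ be a modulus. The following are equivalent:*

(i) *$\varpi(t)=O(t^\alpha)$ when $t\to0$, for some $\alpha>0$;*

(ii) *the inclusion $C^\infty(M)\to C^\varpi(M)$ induces an isomorphism on $HP_*$;*

(iii) *it induces an isomorphism on $HP^*$.*

PROOF. Theorem 4.5 shows that (i) implies (ii). Under (ii) the homology is finite-dimensional, so (iii) follows by duality.

Suppose that (iii) holds. Then the periodic class of the cocycle $\int_Ma_0\,da_1\wedge\cdots\wedge da_m$ is the restriction of the class of a continuous cyclic cocycle $\tau$ on $C^\varpi(M)$, of some degree $n$. Let $\beta$ be a smooth Bott element on the sphere $S^m$. It is a projection if $m$ is even and a unitary if $m$ is odd.

For each integer $p\ge1$, we divide a coordinate cube of $M$ into $p^m$ equal cubes. On each of them we place a rescaled copy of a fixed smooth map of degree one to $S^m$, constant near the boundary. We get a smooth map $f_p:M\to S^m$ of degree $p^m$, with Lipschitz constant at most $Cp$. Since $\varpi(t)$ and $t/\varpi(t)$ are nondecreasing,

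$$\|\beta\circ f_p\|_{C^\varpi}\le C+C\sup_{t>0}\frac{\min(1,pt)}{\varpi(t)}\le\frac C{\varpi(1/p)},$$

and the same bound holds for the adjoint.

The pairing of $\tau$ with the $K$-theory class of $\beta\circ f_p$ can be computed in $C^\infty(M)$. It equals $cp^m$, where $c\ne0$ does not depend on $p$. On the other hand, it is given by a fixed continuous $(n+1)$-linear expression in $\beta\circ f_p$, its adjoint and $1$ ([3], Section III.3). Therefore

$$p^m\le C\,\varpi(1/p)^{-(n+1)}.$$

Since $\varpi$ is increasing, we get $\varpi(t)=O(t^{m/(n+1)})$. $\square$
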